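# THE SQUARE FUNCTION ESTIMATE FOR THE PARABOLOID WITH LOGARITHMIC DEPENDENCE ON THE SCALE

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the constant in the critical square function estimate for the paraboloid from above and from below by powers of the logarithm, in every dimension greater than two.

## 1. Introduction

Consider the paraboloid $S=\{(\xi,-\tfrac12|\xi|^2):\xi\in[0,2]^n\}\subset\mathbb R^{n+1}$ and the extension operator
$$\mathfrak R^*f(x,t)=\int e^{i(x\cdot\xi-t|\xi|^2/2)}f(\xi)\,d\xi .$$
Stein's restriction problem asks for bounds on $\mathfrak R^*f$ in $L^q$ for every $q$ above the critical exponent
$$p=\frac{2(n+1)}{n}.$$
Bourgain–Guth [BG] approached it by separating two situations. For $n=2$, transversal waves are handled by the trilinear estimate of Bennett–Carbery–Tao [BCT], and coplanar waves by $L^4$ orthogonality. With the linear problem in view, Ramos [R] refined this orthogonality and found the sharp dependence of the trilinear estimate on the transversality.

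The square function estimate asks for orthogonality in $L^p$ with no hypothesis on the directions. Let $\theta$ run over the cubes of the grid of side $R^{-1/2}$ contained in $[0,2]^n$. Let $\mathcal S(R)$ be the best constant in
$$\Big\|\sum_\theta F_\theta\Big\|_{L^p(\mathbb R^{n+1})}\le \mathcal S(R)\Big\|\Big(\sum_\theta|F_\theta|^2\Big)^{1/2}\Big\|_{L^p(\mathbb R^{n+1})},$$
for Schwartz functions $F_\theta$ with Fourier support in $\{(\xi,\omega):\xi\in\theta,\ |\omega+\frac12|\xi|^2|\le R^{-1}\}$. In the plane the answer is classical [F], [Co].

**Theorem 1 (Fefferman, Córdoba).** *If $n=1$, then $\mathcal S(R)\le C$.*

For $n\ge2$ the bound $\mathcal S(R)\le C_\varepsilon R^\varepsilon$ was a long-standing conjecture. Carbery [Ca] considered, for the sphere, the stronger conjecture that the constant is bounded, and derived from it sharp Kakeya, restriction and Bochner–Riesz estimates.

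In 2026 OpenAI proved the restriction conjecture for positively curved surfaces in three dimensions [O]. OpenAI also proved the local smoothing conjecture in all dimensions, with a factor $(\log R)^{2/p}$ at the critical exponent; we refer to the exposition of Wang [W]. Temur [T1], [T2] then established the $R^\varepsilon$ bound for $\mathcal S(R)$. The endpoint multilinear estimate for the paraboloid was obtained by Lewko (see the account in [HJ]). What remains is the true size of $\mathcal S(R)$, and our main result concerns this question.

**Theorem 2.** *Let $n\ge2$. There are constants $c,C>0$ such that, for all large $R$,*
$$c\,\frac{(\log R)^{1-\frac1n}}{\log\log R}\ \le\ \mathcal S(R)^p\ \le\ C\,\frac{\log R}{\log\log R}.$$

In three dimensions, where $p=3$, the constant lies between $(\log R)^{1/6}$ and $(\log R)^{1/3}$, both divided by $(\log\log R)^{1/3}$. So Theorem 1 fails in every higher dimension. On the other hand, $\int_{B_R}|\mathfrak R^*f|^p\ge c\log R$ for a fixed smooth bump $f$. Hence $\mathcal S(R)$ is of strictly smaller order than the constant in the critical extension estimate.

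We do not determine the exact order: a factor $(\log R)^{1/n}$ separates the two bounds. We expect the exponent in the lower bound to be the right one.

The upper bound builds on the method of OpenAI. One adjoins two variables to each coordinate, so that time becomes a point $z\in\mathbb R^3$. The wave defines a density $\mu_z$ on $\mathbb R^{3n}$ whose quaternionic Monge–Ampère energy is essentially superharmonic in $z$. This idea is theirs, as is the construction of the conservation law. Propositions 1 and 2 adapt them to the Schrödinger equation, with full proofs.

We add two steps. First, the energy has a logarithmic singularity along the real time axis, of strength at least $c\|\mathfrak R^*f(\cdot,t)\|_p^p$. It therefore dominates the Newtonian potential of this function of $t$. Second, the part of the energy that comes from a single spatial scale costs only $(\log R)^{1-1/n}$, against $\log R$ for the whole. This allows us to use about $\log\log R$ dyadic ranges of the Newtonian kernel at the price of one.

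For the lower bound we arrange focusing beams in a Besicovitch set lying near a hyperplane. The beams are thinner at their focus than the wave packets, so the square function hardly sees the compression.

## 2. Notation

We write $k=p/2=1+\frac1n$. Implicit constants depend only on $n$, unless we say otherwise.

For a function $g$ on $\mathbb R^n$ we put $m_\lambda g(x)=\lambda^{-n}\int_{|y-x|\le\lambda}|g(y)|^2dy$.

$\|h\|_{*,D}=\sum_Q\|h\|_{L^k(Q)}$, where $Q$ runs over a grid of cubes of side $D$.

A point of $\mathbb R^{3n}$ is $X=(x,Y)\in\mathbb R^n\times\mathbb C^n$. Its coordinates come in triples $X_j=(X_{j0},X_{j1},X_{j2})=(x_j,\operatorname{Re}Y_j,\operatorname{Im}Y_j)$. The time variable $z=(t,\tau)\in\mathbb R\times\mathbb C$ is a further triple $X_0$, and $s=|\tau|$.

$G_r$ is the Gaussian probability density on $\mathbb R^{3n}$ with covariance $r^2I$.

We realize the quaternions as the real algebra generated by
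$$e_0=\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad e_1=\begin{pmatrix}i&0\\0&-i\end{pmatrix},\qquad e_2=\begin{pmatrix}0&i\\i&0\end{pmatrix}.$$
A quaternion $q$ is determined by its first column, which is an arbitrary vector of $\mathbb C^2$ and has length $|q|$.

The quaternionic Hessian of a real function $\phi$ is the Hermitian matrix with entries
$$\sum_{\alpha,\alpha'=0}^2e_\alpha\bar e_{\alpha'}\,\partial_{j\alpha}\partial_{l\alpha'}\phi .$$
We call it $H\phi$ when $1\le j,l\le n$ and $\mathbf H\phi$ when $0\le j,l\le n$. A real Hessian $\eta\otimes\eta$ gives the matrix $\eta\eta^*\geq0$, where $\eta_j=\sum_\alpha\eta_{j\alpha}e_\alpha$. Also $\operatorname{tr}H\phi=\Delta_X\phi$.

$\det$ is the Moore determinant, and $\mathcal D$ is its polarization, with $\mathcal D(A,\dots,A)=\det A$. We use the following facts [A1].

- The determinant is a real polynomial on Hermitian matrices, equal to the product of the eigenvalues.
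- The function $t\mapsto\det(A+t\eta\eta^*)$ is affine.
- $\mathcal D\ge0$ on nonnegative matrices.
- If $\mathbf A=\begin{pmatrix}a&b^*\\ b&A\end{pmatrix}$ with $A>0$, and $\Sigma=a-b^*A^{-1}b$, then
$$\det\mathbf A=\Sigma\det A,\qquad q^*\mathbf Aq\ge|q_0|^2\,\Sigma\quad\text{for every } q=(q_0,\dots,q_n). \tag{1}$$

Finally, $\Lambda$ and $N$ are large parameters, with $N$ always chosen last. We set $\beta=\Lambda N^{-3}\le1$ and $\mathbb T=(\mathbb R/N\mathbb Z)^{3n}$. Densities on $\mathbb R^{3n}$ are identified with their periodizations.

## 3. Monge–Ampère energy

**Definition 1.** A function $\phi\in C^\infty(\mathbb T)$ is *admissible* if $A_\phi=\beta I+H\phi\ge0$. We put
$$E(\phi)=-\int_0^1\!\!\int_{\mathbb T}\phi\,\det A_{t\phi}\,dX\,dt .$$
For a Schwartz density $\mu\ge0$ of mass $|\mu|<\Lambda^n$, let $c_\mu=\beta^n-N^{-3n}|\mu|>0$ and
$$\mathcal I(\mu)=\sup_\phi\Big[-\int\phi\,(\mu+c_\mu)-E(\phi)\Big],\qquad \mathcal I_0(\mu)=\sup_{\phi\le0}\Big[-\int\phi\,\mu-E(\phi)\Big].$$
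Both suprema are over admissible functions. Both are nonnegative, and $\mathcal I_0$ is increasing in $\mu$.

**Definition 2.** For $f\in C_c^\infty(\mathbb R^n)$ and $\tau\ne0$, let
$$U=\int e^{i(x\cdot\xi-t|\xi|^2/2)}e^{-|Y-\tau\xi|^2/2s}f(\xi)\,d\xi,\qquad \mu_z(X)=s^{-n}|U|^2 .$$
By Plancherel, $|\mu_z|=(2\pi^2)^n\|f\|_2^2$ for every $z$.

The section proves the next four propositions. The first is the conservation law.

**Proposition 1.** *There is a quaternionic vector $q(z,X)=(q_0,q')$, defined up to sign, with $|q_0|^2=\mu_z$ and $\int|q'|^2dX\le C_f(1+s^{-1})$, such that*
$$\Delta_z\int_{\mathbb R^{3n}}\phi\,\mu_z\,dX=\int_{\mathbb R^{3n}} q^*(\mathbf H\phi)\,q\,dX\qquad(\tau\neq0)$$
*for every smooth $\phi(z,X)$ which is periodic in $X$.*

**Proposition 2.** *Let $J(z)$ be either $\mathcal I(\mu_z)$ or $\mathcal I(\mu_z*G_1)$. Then $J$ is smooth for $\tau\ne0$, and there $\Delta J\le C_f\,\beta\,(1+s^{-1})$.*

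**Proposition 3.** *Let $f\ne0$ and $M\ge1$. If $\Lambda\ge\Lambda_0(f,M)$ and $N$ is large, then*
$$\mathcal I(\mu_z)\ge c_n\|\mathfrak R^*f(\cdot,t)\|_p^p\,\log(1/s)$$
*for $|t|\le M$ and all sufficiently small $s$.*

**Proposition 4.** *Let $\kappa=\frac1{(n+1)(3n+1)}$, $D\ge3$ and $1\le\lambda\le(\log D)^\kappa$. Let $g$ be a Schwartz function on $\mathbb R^n$. If $\Lambda\ge\Lambda_0(g,D)$ and $N$ is large, then*
$$\mathcal I_0\big((|g|^2dx\otimes\delta_{Y=0})*G_1\big)\lesssim\log D\ \|m_\lambda g\|_{*,D}^{\,k}.$$

We begin with the standard variational properties of $E$.

**Lemma 1.**

*(i) Let $A_0$ be a constant Hermitian matrix. Let $(C^{IJ})$ be the symmetric matrix of derivatives of $\det(A_0+H\phi)$ with respect to the real second derivatives $\phi_{IJ}$. Then $\sum_J\partial_JC^{IJ}=0$. The same holds for $\mathbf H$.*

*(ii) If each of $A_2,\dots,A_n$ is a constant plus a quaternionic Hessian on $\mathbb T$, then $\int g\,\mathcal D(Hh,A_2,\dots,A_n)$ is symmetric in $g$ and $h$.*

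*(iii) The derivative of $E$ at $\phi$ is $\chi\mapsto-\int\chi\det A_\phi$, and $E$ is convex on admissible functions. In particular, $E(\vartheta\,\phi*G_r)\le\vartheta E(\phi)$ for admissible $\phi$ and $0\le\vartheta\le1$.*

*(iv) $\mathcal I_0\le\mathcal I\le\mathcal I_0+C\Lambda^{n+1}/N$. On densities of a given mass, $\mathcal I$ is continuous in $L^\infty(\mathbb T)$.*

**Proof.** Let $\mathcal F^{IJ,KL}$ be the second derivatives of the determinant as a function of the real Hessian. The determinant is affine along $\eta\otimes\eta$, so $\sum\mathcal F^{IJ,KL}\eta_I\eta_J\eta_K\eta_L=0$. Differentiating in $\eta$ gives $\sum_{JKL}\mathcal F^{IJ,KL}\eta_J\eta_K\eta_L=0$. Cubes span the symmetric 3-tensors, so
$$\sum_J\partial_JC^{IJ}=\sum_{JKL}\mathcal F^{IJ,KL}\phi_{JKL}=0.$$
This is (i). For $A=A_0+H\phi$ it gives
$$n\int g\,\mathcal D(Hh,A,\dots,A)=-\sum\int C^{IJ}\partial_Ig\,\partial_Jh,$$
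and (ii) follows by polarizing in $A$.

By (ii), the derivative of $E$ is $-\int\chi\int_0^1\frac d{dt}(t\det A_{t\phi})\,dt=-\int\chi\det A_\phi$. The second derivative is $\sum\int C^{IJ}\partial_I\chi\,\partial_J\chi$, and $\sum C^{IJ}\eta_I\eta_J=n\mathcal D(\eta\eta^*,A_\phi,\dots,A_\phi)\ge0$. Since $E$ is translation invariant and $E(0)=0$, (iii) follows.

By (ii), $\int\det A_\phi=\Lambda^n$. So the functional defining $\mathcal I$ does not change when a constant is added to $\phi$, and we may assume $\max\phi=0$. Since $\Delta\phi\ge-n\beta$, Green's representation on $\mathbb T$ at a maximum point gives $\int|\phi|\lesssim\beta N^{3n+2}$. Both statements of (iv) follow. $\blacksquare$

**Proof of Proposition 1.** We follow OpenAI's construction for the wave equation, as presented in [W, §2.1]. Write $\tau=a^2$ and $Y=ab$, with $a=a_1+ia_2\in\mathbb C$ and $b=b_1+ib_2\in\mathbb C^n$. This map is two-to-one and has Jacobian $4s^{n+1}$. In these variables $U=\int\mathcal Kf\,d\xi$, where
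$$\mathcal K=\exp\Big(ix\cdot\xi-\tfrac i2t|\xi|^2-\tfrac12\sum_{\alpha=1,2}|b_\alpha-a_\alpha\xi|^2\Big).$$
Put $V=\int\xi\,\mathcal Kf\,d\xi\in\mathbb C^n$. For $\alpha=1,2$, consider the divergence-free complex vector fields
$$\mathcal X_\alpha=\partial_{a_\alpha}+i(2a_\alpha\partial_t+b_\alpha\cdot\nabla_x),\qquad\mathcal Y_\alpha=\nabla_{b_\alpha}+ia_\alpha\nabla_x .$$
Direct differentiation gives
$$\mathcal X_\alpha\mathcal K=0,\qquad\mathcal Y_\alpha\mathcal K=-b_\alpha\mathcal K,$$
$$\mathcal X_\alpha\overline{\mathcal K}=2\xi\cdot(b_\alpha-a_\alpha\xi)\overline{\mathcal K},\qquad\mathcal Y_\alpha\overline{\mathcal K}=(2a_\alpha\xi-b_\alpha)\overline{\mathcal K}.$$
Hence the field $L_\alpha=\bar U\mathcal X_\alpha+\bar V\cdot\mathcal Y_\alpha$ satisfies
$$\operatorname{div}L_\alpha=b_\alpha\cdot\bar V,\qquad L_\alpha U=-(b_\alpha\cdot\bar V)U,\qquad L_\alpha V=-(b_\alpha\cdot\bar V)V .$$
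These terms cancel in $\operatorname{div}(L_\alpha\otimes\bar L_\alpha)=(\operatorname{div}L_\alpha)\bar L_\alpha+L_\alpha(\bar L_\alpha)$. What is left comes from the coefficients of $\bar{\mathcal X}_\alpha$ and $\bar{\mathcal Y}_\alpha$, and equals
$$-i\big(2|U|^2\partial_t+(U\bar V+\bar UV)\cdot\nabla_x\big).$$
This is purely imaginary. So the real symmetric matrix $\mathcal T=\operatorname{Re}\sum_\alpha L_\alpha\otimes\bar L_\alpha$ is divergence free in $(t,x,a,b)$. It decays rapidly in $(x,b)$. Therefore, for $\zeta(z)\in C_c^\infty(\{\tau\ne0\})$,
$$\int\zeta\;\mathcal T:\nabla^2\phi=\int\phi\;\mathcal T:\nabla^2\zeta, \tag{2}$$
where integrals and Hessians are taken in $(t,x,a,b)$.

We now return to the variables $X_0,\dots,X_n$. Put $\gamma_{\alpha0}=2a_\alpha\bar U$ and $\gamma_{\alpha j}=b_{\alpha j}\bar U+a_\alpha\bar V_j$ for $j\geq 1$. Then, for $0\le j\le n$,
$$L_1X_j=(i\gamma_{1j},\gamma_{1j},\gamma_{2j}),\qquad L_2X_j=(i\gamma_{2j},-\gamma_{2j},\gamma_{1j}).$$
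Let $\gamma_j$ be the quaternion with first column $(\gamma_{1j},\gamma_{2j})$. For a real covector $\eta$, the pair $(\eta(L_1),\eta(L_2))$ is $i$ times the first column of $\sum_j\bar\eta_j\gamma_j$. Thus
$$|\eta(L_1)|^2+|\eta(L_2)|^2=\gamma^*\eta\eta^*\gamma .$$

The second derivatives of the change of variables contribute nothing to $\mathcal T:\nabla^2\phi$. Indeed, the $(a_1,b_1)$ and $(a_2,b_2)$ blocks of $\mathcal T$ are equal, and the mixed block is zero. So $\mathcal T$ annihilates the Hessians of $a_1^2-a_2^2$, $a_1a_2$, $a_1b_1-a_2b_2$ and $a_1b_2+a_2b_1$. By linearity,
$$\mathcal T:\nabla^2\phi=\gamma^*(\mathbf H\phi)\gamma,\qquad\mathcal T:\nabla^2\zeta=|\gamma_0|^2\Delta\zeta .$$

Set $q=\gamma/(2s^{(n+1)/2})$. Then $|q_0|^2=\mu_z$, and (2) is the weak form of the identity. Finally, $|q'|^2\le s^{-n}(s^{-2}|Y|^2|U|^2+|V|^2)$. Plancherel in $x$, followed by the Gaussian integral in $Y$, bounds its integral by $C_f(1+s^{-1})$. $\blacksquare$

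We need the following existence theorem [A2], which we state for the flat torus.

**Theorem 3 (Alesker).** *If $\rho\in C^\infty(\mathbb T)$ is positive and $\int\rho=\beta^nN^{3n}$, then there is a unique $\phi\in C^\infty(\mathbb T)$ of mean zero with $A_\phi>0$ and $\det A_\phi=\rho$.*

In [A2] each quaternionic variable has four real coordinates. When $\rho$ does not depend on the fourth ones, neither does $\phi$, by uniqueness.

**Proof of Proposition 2.** Solve $\det A_\phi=\mu_z+c$, where $c=c_{\mu_z}$ does not depend on $z$. By Lemma 1 (i), the linearized operator is elliptic and in divergence form. The implicit function theorem then shows that $\phi$ is smooth in $(z,X)$. By Lemma 1 (iii), $\phi$ attains the supremum, so
$$J(z)=-\int\phi\,(\mu_z+c)-E(\phi).$$

Let $\mathbf A=\operatorname{diag}(0,\beta I)+\mathbf H\phi$. For every smooth family $\phi$ we have
$$-\Delta_zE(\phi)=\int_{\mathbb T}\det\mathbf A\,dX. \tag{3}$$
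Both sides vanish for $\phi=0$, so it suffices to compare their variations in a direction $\chi$. By Lemma 1 (i), the variation of the right side is $\sum\int\partial_I\partial_J(C^{IJ}\chi)\,dX$. Only the derivatives in $z$ survive the integration, and the $z$ block of $(C^{IJ})$ is $\det A_\phi$ times the identity. We get $\Delta_z\int\chi\det A_\phi$, which is the variation of the left side.

Let $\Sigma$ be the Schur complement of $\mathbf A$. By (1) and (3), $-\Delta_zE(\phi)=\int(\mu_z+c)\Sigma$. By (1) and Proposition 1,
$$\Delta_z\int c\,\phi\ge\int c\,\Sigma,\qquad\Delta_z\int\phi\,\mu_z=\int\big(q^*\mathbf Aq-\beta|q'|^2\big)\ge\int\mu_z\Sigma-\beta\int|q'|^2 .$$
Hence $\Delta J\le\beta\int|q'|^2$.

For $\mu_z*G_1$ the argument is the same. We apply Proposition 1 to $\phi*G_1$ and use $q^*(\mathbf A*G_1)q\ge\mu_z\,(\Sigma*G_1)$. $\blacksquare$

The remaining two proofs use a barrier. For $3\le D\le N/10$, let $\Omega_D=[0,D]^n\times\{|Y|\le1\}$. Choose a smooth function $0\le b\le1$ on $\mathbb R^3$ which equals $1$ on $[0,D]\times\{|y|\le1\}$ and is supported in the unit neighbourhood of this set. Put
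$$\beta'=N^{-3}\int b\le C_1DN^{-3}.$$
Solve $\Delta v_0=b-\beta'$ on $(\mathbb R/N\mathbb Z)^3$ with $\max v_0=0$, and set $v(X)=\sum_{j=1}^nv_0(X_j)$. The Green function of that torus is $O(1/\mathrm{dist})$, uniformly in $N$. Therefore
$$-C\log D\le v\le0,\qquad B:=\beta'I+Hv=\operatorname{diag}(b(X_j))\ge0,\qquad B=I\ \text{ on }\Omega_D. \tag{4}$$

**Proof of Proposition 3.** Write $\psi=\mathfrak R^*f$. Let $\varrho(t,X)\ge0$ and $\chi(X)\geq0$ be smooth and supported in a translate $\Omega$ of some $\Omega_D$, with $\chi=1$ on the support of $\varrho$. In this proof, $O(\cdot)$ may depend on these functions but not on $s$ or $N$.

Put $r=(s+|Y|^2)^{1/2}$, with $s\le1$. Regarding $Y$ as the quaternionic vector $(X_{j1}e_1+X_{j2}e_2)_j$, we have
$$H\log r=2r^{-2}(I-r^{-2}YY^*)\ge0,\qquad\det H\log r=2^nsr^{-2n-2},\qquad r^{-1}I\le Hr\le2r^{-1}I .$$
Also $H(\varrho\log r)=\varrho H\log r+O(r^{-1})$ and $H(\chi r)=\chi Hr+O(1)$. Consider
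$$\phi=\varrho\log r+K_1\chi r+K_2v-K_3,$$
where $v$ is the barrier of $\Omega$. Choosing $K_1,K_2,K_3$ large in this order, independently of $s$ and $N$, we get $H\phi\ge-K_2\beta'I$ and $\phi\le0$. So $\phi$ is admissible once $\Lambda\ge C_1K_2D$. Moreover, $-\phi=\varrho\log(1/r)+O(1)$.

We have $E(\phi)\le\int(-\phi)\det(\beta I+A_\phi)$. The total integral of this determinant is $(2\Lambda)^n$, so the complement of $\Omega$ contributes $O(\Lambda^n)$. On $\Omega$,
$$\det(\beta I+A_\phi)\le2^n\varrho^nsr^{-2n-2}+O(r^{1-2n}).$$
The error times $1+|\log r|$ has bounded integral, and $sr^{-2n-2}$ is a constant multiple of an approximate identity in $Y\in\mathbb C^n$. Thus, as $s\to0$,
$$E(\phi)\le\Big(C_2\int\varrho(t,x,0)^{n+1}dx+o(1)\Big)\log(1/s),$$
where $C_2$ depends only on $n$.

On the other hand, $s^n\mu_z(x,\sqrt s\,Y)\to|\psi(x,t)|^2e^{-|Y|^2}$, and the left side is bounded by $C_{f,M}(1+|x|)^{-2n}e^{-|Y|^2/2}$. Hence
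$$-\int\phi\,\mu_z\ge\Big(\frac{\pi^n}2\int\varrho(t,x,0)|\psi(x,t)|^2dx-o(1)\Big)\log(1/s).$$
Both estimates are uniform for $|t|\le M$. The function $\|\psi(\cdot,t)\|_p$ is continuous and positive. The result follows by taking $\varrho(t,\cdot,0)$ uniformly close in $L^{n+1}$ to a small dimensional constant times $|\psi(\cdot,t)|^{2/n}$. $\blacksquare$

The next lemma is proved by an integration by parts due to Błocki [B] in the complex case. Note that the second inequality has one logarithm fewer than the first.

**Lemma 2.** *Let $\phi=-u$ be admissible, with $0\le u\le K_0:=\Lambda/(C_1D)$. For every translate $\Omega$ of $\Omega_D$,*
$$\int_\Omega u^{n+1}\lesssim(\log D)^nE(\phi),\qquad\int_\Omega u^n\operatorname{tr}A_\phi\lesssim(\log D)^{n-1}E(\phi).$$

**Proof.** Write $A=A_\phi$, and let $T$ be any list of $n-1$ matrices taken from $A$, $B$ and $\beta I+A$. For $1\le j\le n+1$ we have $H(u^j)\ge-ju^{j-1}A$. Also $\beta'u\le\beta$. By Lemma 1 (ii) and (4),
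$$\int u^j\mathcal D(B,T)=\beta'\!\int u^j\mathcal D(I,T)+\int v\,\mathcal D(H(u^j),T)\lesssim\log D\int u^{j-1}\mathcal D(\beta I+A,T).$$
Apply this $n$ times to $\int u^{n+1}\det B$, and $n-1$ times to $\int u^n\mathcal D(A,B,\dots,B)$. These two integrals control the left sides, because $B=I$ on $\Omega$.

In both cases the last integral obtained is at most $\int u\det(\beta I+A)$. This is $\lesssim E(\phi)$, since $A_{t\phi}\ge\min(t,1-t)(\beta I+A)$. $\blacksquare$

**Proof of Proposition 4.** Let $\phi=-u\le0$ be admissible. Write $u_r=u*G_r$ and $A_r=A_\phi*G_r$. We have to bound
$$\int u_1(x,0)|g(x)|^2dx-E(\phi). \tag{5}$$

Suppose first that $K=\max u_1$ exceeds $K_0$. The function $(K_0/K)u_2$ is at most $K_0$ everywhere, and is $\gtrsim K_0$ on some unit ball. Lemma 2 and Lemma 1 (iii) give
$$K_0^{n+1}\lesssim(\log D)^n(K_0/K)E(\phi).$$
If $\Lambda$ is large, this forces $E(\phi)\ge K\|g\|_2^2$, so (5) is not positive.

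Suppose now that $K\le K_0$. We have $\partial u_r/\partial(r^2)=\frac12\Delta u_r\ge-\frac12\operatorname{tr}A_r$. Also $G_r\le\lambda^{3n}G_\lambda$ for $1\le r\le\lambda$. Therefore
$$u_1-u_\lambda\le\min\big(\lambda^{3n}u_\lambda,\ \lambda^{3n+2}\operatorname{tr}A_\lambda\big)\le\lambda^{3n+1}(u_\lambda^n\operatorname{tr}A_\lambda)^{\frac1{n+1}} .$$
Put
$$\Phi=u_{2\lambda}+\lambda^{3n+1}(u_{2\lambda}^n\operatorname{tr}A_{2\lambda})^{\frac1{n+1}} .$$
Since $G_\lambda(X)\lesssim G_{2\lambda}(X+X')$ for $|X'|\le2\lambda$, we get $u_1(x,0)\lesssim\Phi(x',Y)$ whenever $|x'-x|\le\lambda$ and $|Y|\le1$.

We apply Lemma 2 to $\phi*G_{2\lambda}$. The hypothesis on $\lambda$ says that $\lambda^{3n+1}\le(\log D)^{1/(n+1)}$, so
$$\|\Phi\|_{L^{n+1}(\Omega)}\lesssim(\log D)^{\frac n{n+1}}E(\phi)^{\frac1{n+1}}$$
for every translate $\Omega$ of $\Omega_D$. By Hölder's inequality on each cube of side $D$,
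$$\int u_1(x,0)|g|^2dx\lesssim\int_{\mathbb R^n}\int_{|Y|\le1}\Phi(x,Y)\,m_\lambda g(x)\,dY\,dx\lesssim(\log D)^{\frac n{n+1}}E(\phi)^{\frac1{n+1}}\|m_\lambda g\|_{*,D}.$$
Young's inequality now bounds (5) by $C\log D\,\|m_\lambda g\|_{*,D}^k$. $\blacksquare$

## 4. Square function estimate

The upper bound is a consequence of the following weighted estimate.

**Theorem 4.** *Let $f\in C_c^\infty(\mathbb R^n)$ and $g=\mathfrak R^*f(\cdot,0)$. For $D\ge3$ and $1\le\lambda\le(\log D)^\kappa$,*
$$\int_{\mathbb R}\frac{\|\mathfrak R^*f(\cdot,t)\|_p^p}{1+|t|}\,dt\lesssim\log D\ \|m_\lambda g\|_{*,D}^{\,k}.$$

**Proof of Theorem 2, upper bound.** Put $r=R^{1/2}$, $\lambda=(\log R)^\kappa$ and $\sigma=R\lambda^{-2}$. Note that $\mathfrak R^*f(\cdot,t)=e^{it\Delta/2}g$. We rescale Theorem 4 by $(x,t)\mapsto(\sigma^{1/2}x,\sigma t)$, with $D=R^2\sigma^{-1/2}\in[R,R^2]$. This gives
$$\int_{\mathbb R}\frac{\|e^{it\Delta/2}g\|_p^p}{\sigma+|t|}\,dt\lesssim\log R\ \|m_rg\|_{*,R^2}^{\,k}. \tag{6}$$

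We claim that, if $\hat g$ is smooth and supported in $[0,2]^n$, then
$$\int_{|t|\le R}\frac{\|e^{it\Delta/2}g\|_p^p}{\sigma+|t|}\,dt\lesssim\log R\ \|m_rg\|_k^k. \tag{7}$$
Let $P$ be a fixed multiplier in $C_c^\infty$ which equals $1$ on $[0,2]^n$, and let $w=(1+|x|)^{-2n}$. For each cube $Q$ of side $R^2$, put $g_Q=P(\chi_{3Q}\,g)$. Then $|g_Q|^2\lesssim(\chi_{3Q}|g|^2)*w$, and so
$$\|m_rg_Q\|_{*,R^2}\lesssim\|m_rg\|_{L^k(5Q)}.$$
For $|t|\le R$, the kernel of $e^{it\Delta/2}P$ decays rapidly in $|x|\ge R^2$. Hence
$$|e^{it\Delta/2}(g-g_Q)|\lesssim R^{-n}|g|*w\qquad\text{on }Q.$$
Moreover $|g|^2\lesssim r^n(m_rg)*w$, so $R^{-np}\|g\|_p^p\lesssim\|m_rg\|_k^k$. Applying (6) to each $g_Q$ and summing over $Q$, we obtain (7).

For $j\geq1$ we have $\|m_{2^{j/2}r}g\|_k\lesssim\|m_rg\|_k$. So (7) with $2^jR$ in place of $R$ controls the range $|t|\sim2^jR$, and we conclude that
$$\int_{\mathbb R}\frac{\|e^{it\Delta/2}g\|_p^p}{(\sigma+|t|)(1+|t|/R)^2}\,dt\lesssim\log R\ \|m_rg\|_k^k. \tag{8}$$

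Now let $F=\sum_\theta F_\theta$. Choose a Schwartz function $\zeta$ on $\mathbb R$ with $\hat\zeta=1$ on $[-1,1]$, and put $\zeta_T=T^{-1}\zeta(\cdot/T)$. Because of the Fourier support of $F$, for every $T\le R$ we have
$$F(\cdot,t)=\int\zeta_T(t-t_0)\,e^{i(t-t_0)\Delta/2}F(\cdot,t_0)\,dt_0 .$$
By the inequalities of Minkowski and Jensen,
$$\|F\|_p^p\lesssim\iint|\zeta_T(t)|\ \|e^{it\Delta/2}F(\cdot,t_0)\|_p^p\,dt\,dt_0 .$$
We sum this over the dyadic $T\in[\sigma,R]$. There are $\gtrsim\log\log R$ of them, and $\sum_T|\zeta_T(t)|\lesssim(\sigma+|t|)^{-1}(1+|t|/R)^{-2}$. By (8),
$$\log\log R\ \|F\|_p^p\lesssim\log R\int\|m_rF(\cdot,t_0)\|_k^k\,dt_0 .$$

Finally, take a Schwartz function $\eta$ on $\mathbb R^n$ with $\hat\eta$ compactly supported and $|\eta|\ge1$ on the unit ball. The functions $y\mapsto\eta((x-y)/r)F_\theta(y,t_0)$ have boundedly overlapping Fourier supports. Hence
$$m_rF(\cdot,t_0)\lesssim\Big(\sum_\theta|F_\theta(\cdot,t_0)|^2\Big)*r^{-n}|\eta(\cdot/r)|^2,$$
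and Young's convolution inequality finishes the proof. $\blacksquare$

**Proof of Theorem 4.** Assume $f\ne0$, and let $\mathcal B\subset\mathbb R^3$ be the ball of radius $\frac12$ centered at $(t,\tau)=(0,1)$.

We can write $\mu_z=s^{-n}e^{-|Y|^2/s}|\Psi(x-i\operatorname{Re}(\bar\tau Y)/s)|^2$ with $\Psi$ entire on $\mathbb C^n$. So, for every $Y_0$, the function $\mu_ze^{|Y-Y_0|^2/s}$ has a subharmonic logarithm and is subharmonic on $\mathbb R^{3n}$. The mean value inequality on unit balls gives
$$\mu_z\le C_0\,\mu_z*G_1\qquad(z\in\mathcal B). \tag{9}$$

Fix $T\ge1$ and $M\ge4T$, and then $\Lambda$ large enough for Propositions 3 and 4. Below, $o(1)$ refers to $N\to\infty$. Put
$$J_1(z)=\mathcal I(\mu_z)+\epsilon(z),\qquad J_2(z)=\mathcal I(C_0\mu_z*G_1)+\epsilon(z),\qquad\epsilon(z)=C_f'\,\beta\,(3M^2-|z|^2-s).$$
Then $0\le\epsilon=o(1)$ on $\{|z|\leq M\}$, and $\Delta(|z|^2+s)=6+s^{-1}$. By Proposition 2, applied to $f$ and to $C_0^{1/2}f$, both functions are nonnegative and superharmonic in $\{|z|<M,\ \tau\ne0\}$ if $C_f'$ is large.

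We first bound $J_1$ from below. Let $h(t)=c_n\|\mathfrak R^*f(\cdot,t)\|_p^p$ and
$$\mathcal N(z)=\frac14\int_{-T}^T\frac{h(t')}{|z-(t',0)|}\,dt'.$$
This function is harmonic off the axis. For $|t|\le M$ and small $s$ it is at most $\frac34h(t)\log(1/s)$, since $h$ is continuous and positive. By Proposition 3, $J_1\ge\mathcal N$ near the axis. On $|z|=M$ we have $\mathcal N\le C_{f,T}/M$. The minimum principle gives $J_1\ge\mathcal N-C_{f,T}/M$. Hence
$$\int_{-T}^T\frac{h(t)}{1+|t|}\,dt\lesssim\inf_{\mathcal B}J_1+\frac{C_{f,T}}M. \tag{10}$$

By (9), the monotonicity of $\mathcal I_0$ and Lemma 1 (iv), we have $J_1\le J_2+o(1)$ on $\mathcal B$.

As $z\to(t,0)$, the density $\mu_z*G_1$ converges uniformly on $\mathbb T$ to $\pi^n(|\mathfrak R^*f(\cdot,t)|^2dx\otimes\delta_{Y=0})*G_1$. So $J_2$ extends continuously to the axis. A line is a polar set in $\mathbb R^3$, and therefore $J_2$ is superharmonic in the whole ball $\{|z|<M\}$. The mean value inequality on $\{|z|<2\}\supset\mathcal B$, Lemma 1 (iv) and Proposition 4 give
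$$\inf_{\mathcal B}J_2\lesssim J_2(0)\lesssim\log D\ \|m_\lambda g\|_{*,D}^{\,k}+o(1).$$
We insert this in (10) and let $N$, $M$ and $T$ tend to infinity, in this order. $\blacksquare$

**Proof of Theorem 2, lower bound.** We use a variant of Keich's planar construction [K], and random signs as in [BCSS]. Put $r=R^{1/2}$, and choose an integer $m$ such that $\delta=2^{-m}$ and $K=\delta r$ satisfy
$$(\log R)^n\le K<2(\log R)^n .$$
Then $m\sim\log R$. Let $T=c\delta^{-2}$, with $c$ a small dimensional constant, and $V=\delta^{-2n-1}$. For $\varepsilon\in\{0,1\}^m$ consider the line
$$y_\varepsilon(t)=\sum_{j=1}^m\varepsilon_j2^{-j}\Big(2-\frac jm\Big)\Big(t-\frac{jT}m\Big),$$
and call its slope $v_\varepsilon\in[0,2-\delta]$. These lines have three properties.

(a) The slopes are $\delta$-separated.

(b) For $|t|\ge3T$, the points $y_\varepsilon(t)$ are $\delta|t|/2$-separated.

(c) For $0\le t\le T/2$, the $\delta T$-neighbourhood of $\{y_\varepsilon(t)\}_\varepsilon$ has measure $\lesssim T/m$.

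Indeed, if $d_1\ge\dots\ge d_m>0$, then the sums $\sum\varepsilon_j2^{-j}d_j$ are $\delta d_m$-separated. This gives (a). It also gives (b), because $(2-j/m)|t-jT/m|$ decreases in $j$ when $|t|\ge3T$.

For (c), let $j_0=\lfloor mt/T\rfloor+1$. The sum over $j<j_0$ takes at most $2^{j_0}$ values, and the sum over $j\ge j_0$ is $O(2^{-j_0}T/m)$. Since $2^{j_0}\delta\lesssim1/m$, (c) follows.

For $\nu=(\varepsilon^1,\dots,\varepsilon^{n-1})$, let $y_\nu(t)=(y_{\varepsilon^1}(t),\dots,y_{\varepsilon^{n-1}}(t),0)$, and let $\xi_\nu$ be its velocity. By (a), the cubes $Q_\nu=\xi_\nu+[0,\delta]^n$ have disjoint interiors. Each contains about $K^n$ cubes $\theta$. For $\theta\subset Q_\nu$ set
$$F_\theta(x,t)=\pm_\nu\,\delta^{-n}\,\eta(t/R)\ \mathfrak R^*\varphi_\theta\big(x-y_\nu(0),t\big),$$
and set $F_\theta=0$ for the other cubes. Here $\varphi_\theta\ge0$ is a fixed smooth bump rescaled to $\theta$. The function $\eta$ is Schwartz on $\mathbb R$, with $\operatorname{supp}\hat\eta\subset[-1,1]$ and $|\eta|\ge1$ on $[0,1]$.

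We first bound the sum from below. On the tube
$$P_\nu=\{0\le t\le T/2,\ |x-y_\nu(t)|_\infty\le\delta T\}$$
the phase varies by $O(c)$ as $\xi$ ranges over $Q_\nu$. So $|\sum_{\theta\subset Q_\nu}F_\theta|\gtrsim1$ there. We have $\sum|P_\nu|\sim V$, while $|\bigcup P_\nu|\lesssim Vm^{1-n}$ by (c). Averaging over the signs and using Hölder's inequality, we find signs for which
$$\Big\|\sum_\theta F_\theta\Big\|_p^p\gtrsim\int\Big(\sum_\nu\chi_{P_\nu}\Big)^k\gtrsim V\,m^{1-\frac1n}. \tag{11}$$

We turn to the square function. Each $F_\theta$ is a wave packet of height $K^{-n}$. It decays rapidly away from the tube of radius $r$ and length $R$ around $y_\nu(0)+t\xi_\theta$, where $\xi_\theta$ is the center of $\theta$. Put
$$W=\max(r,\delta|t|),\qquad w_W(y)=W^{-1}(1+|y|/W)^{-2},\qquad\rho_t(y)=\delta\sum_\varepsilon w_W(y-y_\varepsilon(t)).$$
Summing first over $\theta\subset Q_\nu$ and then over $\nu$, we get
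$$\sum_\theta|F_\theta(x,t)|^2\lesssim(1+|t|/R)^{-2}\,\delta^{1-2n}\,w_W(x_n)\prod_{j<n}\rho_t(x_j).$$
Since $\int\rho_t\lesssim1$, Hölder's inequality gives $\int\rho_t^k\lesssim(\int\rho_t^2)^{1/n}$. Therefore
$$\int\Big(\sum_\theta|F_\theta(x,t)|^2\Big)^kdx\lesssim(1+|t|/R)^{-2}\,V\Big(\frac\delta W\Big)^{\frac1n}\Big(\int\rho_t^2\Big)^{1-\frac1n}. \tag{12}$$

If $|t|\ge3T$, then (b) gives $\rho_t\lesssim|t|^{-1}$. The right side of (12) is then
$$\lesssim(1+|t|/R)^{-2}\,\frac V{|t|}\min\Big(1,\frac{K|t|}R\Big)^{\frac1n},$$
and the integral of this in $t$ is $\lesssim V\log K$.

If $|t|\le3T$, then $W=r$. By (a),
$$\int_{|t|\le3T}\int\rho_t^2\,dy\,dt\lesssim\frac{\delta T}r+\delta^2\sum_{\varepsilon\ne\varepsilon'}\frac1{|v_\varepsilon-v_{\varepsilon'}|}\lesssim m .$$
By Hölder's inequality in $t$, this range contributes
$$\lesssim V(\delta T/r)^{\frac1n}m^{1-\frac1n}\lesssim VK^{-\frac1n}m^{1-\frac1n}\lesssim V .$$

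Altogether, $\|(\sum|F_\theta|^2)^{1/2}\|_p^p\lesssim V\log\log R$. Comparing with (11) gives the lower bound. $\blacksquare$
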